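# Linear independence of the Khovanov–Rozansky concordance invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** The concordance homomorphisms $s_2,s_3,\dots$ arising from Gornik's deformation of $\mathfrak{sl}_N$ homology, together with the Rasmussen invariants over all the fields $\mathbb F_p$, are linearly independent. The spectral sequences of Lee and Gornik can be arbitrarily long. The main tool is a construction of a knot on which every such homomorphism takes the maximum of its values on two given knots.

## 1. Introduction

Extending work of Lee, Gornik [Go] deformed $\mathfrak{sl}_N$ homology using the polynomial $X^N-1$ and obtained a spectral sequence with a very simple limit. Following Rasmussen [Ra], Wu and Lobb [Wu, Lo] extracted a concordance homomorphism $s_N$ from this limit. We normalize it to be a *slice-torus invariant*: a real-valued concordance homomorphism that is at most the slice genus, with equality on positive torus knots.

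More generally, a *specialization* $\alpha$ consists of a field $\mathbb F$, a monic polynomial of degree $N\ge2$ over $\mathbb F$, and a simple root $\rho\in\mathbb F$. It gives a slice-torus invariant $s_\alpha$ (see §2, and [LL] over $\mathbb C$). The choice $(\mathbb C,X^N-1,1)$ gives $s_N$. The choice $(\mathbb F,X^2-X,0)$ gives half the Rasmussen invariant $s^{\mathbb F}$. Call $\alpha$ *regular* if the coefficient of $(X-\rho)^2$ in its polynomial is nonzero. Both examples are regular.

### Previous results

* **Dependence on $N$.** Lewark [Le] proved that some of the $s_N$ are linearly independent. Lewark and Lobb [LL] predicted that $\{\tau,s_2,s_3,\dots\}$ is linearly independent, where $\tau$ is the Ozsváth–Szabó invariant.
* **Dependence on the field.** Computer calculations distinguish the invariants $s^{\mathbb F}$ in a few small characteristics [LS, LZ, S1]. Lewark–Zibrowius and Schütz conjectured that every prime gives an independent invariant. Independence is known on the group of abstract knot-like complexes [Li], but those complexes need not come from knots.
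* **Length of the spectral sequence.** Manolescu and Marengon [MM] found a knot with a higher Lee differential over $\mathbb Q$. Schütz [S2] found a knot of $X$-torsion order $4$. I know of no earlier unboundedness result over a field.

### New results

**Theorem A.** For any knots $K_0,K_1$ there is a knot $K_0\vee K_1$ such that
$$s_\alpha(K_0\vee K_1)=\max\{s_\alpha(K_0),s_\alpha(K_1)\}$$
for all specializations $\alpha$ simultaneously. Moreover, $\phi(K_0\vee K_1)\ge\max\{\phi(K_0),\phi(K_1)\}$ for every slice-torus invariant $\phi$.

**Theorem B.**

1. Any family of pairwise distinct invariants $s_\alpha$ is linearly independent over $\mathbb R$.
2. Regular specializations with different pairs $(N,\operatorname{char}\mathbb F)$ give distinct invariants. In particular, $\{s_N\}_{N\ge2}\cup\{s^{\mathbb F_p}\}_{p\text{ prime}}$ is linearly independent.
3. The family $\{\tau,s_2,s_3,\dots\}$ is linearly independent.

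**Theorem C.**

1. For every prime $p$ there is a knot with $s_\alpha=1$ for all $\alpha$ of characteristic $p$, and $s_\alpha=0$ for all other $\alpha$. Hence any even integers $a_0,a_2,a_3,a_5,\dots$ with $a_p=a_0$ for almost all $p$ are the Rasmussen invariants of one knot over $\mathbb Q,\mathbb F_2,\mathbb F_3,\mathbb F_5,\dots$.
2. Every integer sequence $(m_N)_{N\ge2}$ that is an affine function of $N$ for large $N$ equals $((N-1)s_N(K))_{N\ge2}$ for some knot $K$.

**Theorem D.** For every $d\ge1$ there is a knot whose deformed homology, for every $\alpha$, has torsion order at least $d(N-1)$. For every $N$, its Gornik spectral sequence has a nonzero differential changing quantum degree by at least $2d(N-1)$. In particular, Lee's spectral sequence, and the reduced Bar-Natan spectral sequence over any field, can be arbitrarily long.

We start from Rozansky's idea that, for $N=2$, infinite twisting computes Hochschild homology [Ro]; see also [Wi]. In §3 we prove this for every $N$ on two and four alternately oriented strands. Four strands admit two crossingless matchings, so each twist region acts as a switch. Networks of switches then build homotopy colimits of knot complexes. The resulting knots are very large, but no computer calculation is needed for them.

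## 2. Background

Fix $N$ and $\mathbb F$, and put $n=N-1$. Let
$$\Bbbk=\mathbb F[e_1,\dots,e_N],\qquad P(X)=X^N-e_1X^{N-1}+\dots\pm e_N,\qquad A=\Bbbk[x]/P(x).$$
Unadorned tensor products are over $\Bbbk$. "Degree" means cohomological degree. The variable $x$ has $q$-degree $2$, and $\{j\}$ raises $q$-degree by $j$.

We use equivariant $\mathfrak{gl}_N$ homology defined by foams [RW, ETW]. Over $\mathbb C$ it recovers the deformed matrix factorization theories [RoW]. We need the following standard facts.

**(F1)** An oriented tangle diagram has a bounded complex of webs, compatible with planar gluing. Isotopic tangles have homotopy equivalent complexes. Write $R$ for the oriented resolution and $B$ for the thick edge. A positive crossing is $R\{-n\}\to B\{-n-1\}$ in degrees $0,1$. A negative crossing is $B\{n+1\}\to R\{n\}$ in degrees $-1,0$. The composite $R\to B\to R$ is the difference of the dots on the two strands, up to sign.

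**(F2)** For webs with $2k$ endpoints, $\operatorname{Hom}(W,W')$ is the state space of the closed web obtained by gluing $W'$ to the reflection of $W$, shifted by $kn$. On circles the theory is the TQFT of $A$. A circle gives $A\{-n\}$, a merge is multiplication, and a split sends $1$ to
$$\delta(x,y)=\pm\frac{P(x)-P(y)}{x-y},$$
with a fixed sign. Saddles have $q$-degree $n$. Put $w=\delta(x,x)=\pm P'(x)$.

**(F3)** Dots on the same strand act homotopically. If $x,y$ are the incoming dots of $B$ and $y'$ is an outgoing dot, then $\delta(x,y)=0$ and $(y'-x)(y'-y)=0$ on $B$.

**(F4)** The MOY circle, digon and square relations hold as direct sum decompositions.

**(F5)** The complex $C(D)$ of a based link diagram is finitely generated and free over $A$. Its generators have $q$-degrees in $[-c_0n,c_0n]$, where $c_0$ depends only on $D$. We have $C(D\#D')\simeq C(D)\otimes_AC(D')\{n\}$. The mirror diagram has complex $\operatorname{Hom}_A(C(D),A)\{-2n\}$, and this duality reverses saddles.

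Homogenizing a specialization $\alpha$ gives a graded map $A\to\mathbb F[t]$. It sends $x$ to $\rho t$ and $w$ to a nonzero multiple of $t^n$. Write $M_\alpha=M\otimes_A^L\mathbb F[t]$. The deformed homology in Theorem D is $H^*(C(K)_\alpha)$. Its torsion order is the least $j$ for which $t^j$ kills all its torsion.

The following is Gornik's argument.

**Lemma 2.1.** The complex $C(D)_\alpha[t^{-1}]$ has a rank one summand in degree $0$, called the *principal summand*, on which saddles act by isomorphisms. For a knot, the complementary summand is acyclic.

*Proof.* Each dot $y$ gives an idempotent $\delta(\rho t,y)/w$, on whose image $y=\rho t$. The principal summand is where all these idempotents equal $1$. A thick edge contributes nothing there, because (F3) would give $w=0$. The oriented resolution contributes rank one, and merges and splits act by $1$ and $w$.

The idempotent at the base point is always $1$. For a knot, all the idempotents are homotopic. So the identity of every other summand is null-homotopic. ∎

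Call a bounded above complex $M$ of finitely generated free graded $A$-modules *knot-like* if, for each $\alpha$, $H^*(M_\alpha)[t^{-1}]$ has rank one and lies in degree $0$. A map is *local* if it induces isomorphisms of these groups. Let $\nu_\alpha(M)$ be the least $q$-degree of a nontorsion class in $H^0(M_\alpha)$. For a knot, write $\nu_\alpha(K)=\nu_\alpha(C(K))$. Then
$$s_\alpha(K)=-\frac{\nu_\alpha(K)+n}{2n}.$$
By (F5), $s_\alpha$ is additive and changes sign under mirroring. It equals $1$ on the positive trefoil.

## 3. Twisted handles

### Sites

A *site* is a disc left blank in a diagram, with $2k$ *legs*, alternately incoming and outgoing. It is *narrow* if $k=1$ and *wide* if $k=2$. A *filling* is a crossingless matching of the legs. Let $\mathcal H$ be the category of fillings and foams, regarded also as an algebra with idempotents.

A narrow site is just a marked point, and $\mathcal H=A$. A wide site has two fillings. Each has endomorphism ring $A\otimes A$. The morphisms from one to the other form a free $A$-module generated by the saddle $S$, and $SS=\delta$.

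A based diagram with sites gives a complex of modules over $A$ and the algebras of all its sites.

**Lemma 3.1.** Let $\mathsf X,\mathsf Y$ be tangle diagrams in a disc, each with one site. Suppose that:

* $\mathsf Y$ has no crossings or closed components;
* all legs run to the boundary of the disc, and corresponding legs of $\mathsf X$ and $\mathsf Y$ run to the same point;
* $\mathsf X(a)$ is isotopic to $\mathsf Y(a)$ for every filling $a$.

Then replacing $\mathsf Y$ by $\mathsf X$ in a diagram, away from the base point, preserves its complex of modules up to quasi-isomorphism.

*Proof.* Choose homotopy equivalences $\varphi_a:\mathsf Y(a)\to\mathsf X(a)$. They commute with dots up to homotopy, since dots slide to the boundary.

For a wide site with fillings $a\neq b$, the $q$-degree $n$ part of $\operatorname{Hom}(\mathsf Y(a),\mathsf Y(b))$ is spanned by the saddle, by (F2). So the two saddles of $\mathsf X$ correspond to scalar multiples of those of $\mathsf Y$. The scalars are mutually inverse because $SS=\delta\ne0$. After rescaling one $\varphi_a$, the family $\varphi$ is natural up to homotopy.

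The complex of $\mathcal H$-bimodules $\bigoplus_{a,b}\operatorname{Hom}^\bullet(\mathsf Y(a),\mathsf X(b))$ has cohomology only in degree $0$. Hence $\varphi$ lifts to a map into this complex from the bar resolution of $\mathcal H$. We obtain strictly $\mathcal H$-linear maps
$$\mathsf Y\longleftarrow\operatorname{Bar}(\mathcal H)\otimes_{\mathcal H}\mathsf Y\longrightarrow\mathsf X$$
that are homotopy equivalences for each filling. Glue these maps to the rest of the diagram. ∎

We use three instances of the lemma:

* passing a site over or under a strand;
* inserting full twists in its legs;
* inserting a half twist in three consecutive legs of a wide site, which exchanges the two incoming or the two outgoing legs.

In particular, marked points can slide through crossings.

### Handle diagrams

A *handle* is a pair of sites of the same size, with a bijection between their legs exchanging incoming and outgoing legs. A *handle diagram* $\mathcal D$ is a based diagram with sites, some of which are paired into handles. Its *connectivity* is that of the abstract 1-manifold obtained by joining paired legs. Adding a narrow handle between two components merges them. Let $k(\mathcal D)$ be the sum of the numbers $k$ over all handles.

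The bijection of a handle identifies the algebra of one site with the opposite algebra of the other. Let $\Lambda$ be the tensor product of one algebra $\mathcal H$ for each handle. The complexes of the filled diagrams form a $\Lambda$-bimodule $T(a,b)=C(\mathcal D(a,b))$, contravariant in $a$ and covariant in $b$. Let $HH(\mathcal D)=HH(\Lambda;T)$ be its Hochschild complex, with terms
$$T(a_j,a_0)\otimes\Lambda(a_0,a_1)\otimes\dots\otimes\Lambda(a_{j-1},a_j)$$
shifted down $j$ degrees. We may equally use a tensor product of bar resolutions of tensor factors of $\Lambda$.

**Proposition 3.2.** There are diagrams $L_m$ for $m\geq1$ and a constant $c$, all independent of $N$ and $\mathbb F$, with the following properties.

1. $L_m$ has the unpaired sites and the connectivity of $\mathcal D$. It is obtained from each $\mathcal D(a,a)$ by isotopy and $k(\mathcal D)$ saddles.
2. There is a morphism $HH(\mathcal D)\{nk(\mathcal D)\}\to C(L_m)$ in the derived category of modules over $A$ and the algebras of the unpaired sites. Its cone has cohomology only in degrees $\le c-m$.
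3. Suppose $\mathcal D$ is connected and has no unpaired sites. Then $HH(\mathcal D)$ is knot-like. Each map $T(a,a)_\alpha\to HH(\mathcal D)_\alpha$ is surjective on cohomology after inverting $t$.

*Proof.* In a product of tangles, the left factor is on top. Let $F$ be the full twist on $2k$ alternately oriented strands, with the handedness that makes crossings between oppositely oriented strands negative. Regard a filling $a$ as a collection of cups, and write $\bar a$ for its reflection.

*Step 1: $F^2$ is equivalent to a complex $\Phi$ in degrees $\le0$ such that $\Phi^0$ is a sum of shifted webs of the form $aW$.*

For $k=1$ this is immediate, already for $F$. For $k=2$, write
$$F=\Sigma\,\sigma_1^2\sigma_3^2,\qquad \Sigma=(\sigma_2\sigma_1\sigma_3\sigma_2)^2 .$$
By (F4), the complex of $\sigma_i^2$ consists of copies of $\cup_i\cap_i$ in degrees $\le0$ and of the identity in degree $-2$. For $i=1,3$ we have $\Sigma\cup_i\simeq\cup_i$ by isotopy. Thus $F$ is assembled from webs $\cup_iW$ in degrees $\le0$ and from $\Sigma$ shifted down four degrees.

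The tangle $\Sigma$ has four positive crossings, so its top degree is $4$. Its uppermost crossing is negative and is between oppositely oriented strands. Its degree $4$ term therefore has the form $\cup_2W$. So $F$ is equivalent to a complex in degrees $\le0$ whose degree $0$ term is a sum of webs $\cup_iW$.

Now multiply by another $F$. We have $F\cup_i\simeq\cup_iF'$, where $F'$ is the two-strand twist. The case $k=1$ finishes Step 1.

*Step 2: comparison with the bar complex.* Let $\mathbf P$ be the bar complex with terms
$$a_0\otimes\mathcal H(a_0,a_1)\otimes\dots\otimes\mathcal H(a_{j-1},a_j)\otimes\bar a_j\,\{kn\}.$$
The $k$ saddles from $a\bar a$ to the identity tangle define an augmentation $\mathbf P\to1$. Let $\mathbf Q$ be its cone. Since $\bar a\,b\{kn\}=\mathcal H(a,b)$, the usual bar contraction gives $\mathbf Qb\simeq0$ for every filling $b$.

As $Fb\simeq b$, it follows that $\mathbf QF^{2j}\Phi^0\simeq0$. Hence
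$$\mathbf QF^{2j+2}\simeq\mathbf QF^{2j}\Phi^{<0}.$$
By induction, the cone of $\mathbf PF^{2m}\to F^{2m}$ is equivalent to a complex in degrees $\le-m$. Its source and target are equivalent to complexes in degrees $\le0$.

*Step 3: construction of $L_m$.* Use Lemma 3.1 to move the two sites of each handle until they face each other with the prescribed bijection of legs. Let $c$ be the number of positive crossings at this stage. Define $L_m$ by replacing each facing pair with $F^{2m}$.

Inserting $\mathbf P$ instead gives $HH(\mathcal D)\{nk(\mathcal D)\}$. By Lemma 3.1, so does inserting $\mathbf PF^{2m}$. Step 2 now gives (2), and (1) is clear.

The degree bound in (2) survives specialization. Letting $m\to\infty$ shows that $HH(\mathcal D)$ is knot-like in (3). The composite from $T(a,a)$ to $C(L_m)$ is an equivalence followed by saddles, so Lemma 2.1 gives surjectivity. ∎

To *identify* two marked points is to apply $-\otimes^L_{A\otimes A}A$ to their actions. This is the effect of a narrow handle.

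**Lemma 3.3.** Take a based knot diagram $D$ and $c$ further disjoint circles. Identify pairs of marked points so that the resulting graph on the set of components is connected. The result is equivalent over $A$ to
$$C(D)\{-cn\}\otimes_A(A\oplus Z),$$
where $Z$ is a free complex in negative degrees on which $w$ is null-homotopic. The inclusion of the first summand labels every circle by $1$.

*Proof.* Slide all marked points on $D$ to the base point. The identifications along a spanning tree remove the circles. Each remaining identification tensors the complex over $A$ with
$$A\otimes^L_{A\otimes A}A\simeq[\cdots\xrightarrow{w}A\xrightarrow{0}A\xrightarrow{w}A\xrightarrow{0}A].$$
This comes from the periodic resolution with maps $x-y$ and $\delta(x,y)$. It is the sum of $A$ and cones of $w$ in negative degrees. ∎

## 4. Long spectral sequences

A *row* consists of two antiparallel horizontal strands passing through consecutive wide sites. A filled site is *open* if both strands pass through, and *cut* otherwise. A *ring* is a row closed up around an annulus. A ring with $j$ cut sites consists of $j$ circles if $j>0$, and of two circles if $j=0$.

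Let $G$ be a graph with edge set $E$. Give each vertex a ring with one site for each incident edge. Pair the two sites of each edge so that cut corresponds to open. The objects of $\Lambda$ are then the orientations of $G$: an edge is cut at its head and open at its tail. Add narrow handles to obtain a connected handle diagram $\mathcal D_G$.

Identifying all dots, in the ordinary non-derived sense, turns each $T(a,b)$ into a free $A$-module of rank one. It turns the wide algebra $\mathcal H$ into an $A$-linear category with rank one morphism modules and relation $SS=w$. Thus $HH(\mathcal D_G)$ maps to the normalized Hochschild complex $\overline{HH}$ of these quotients, taken over $A$.

A basis element of $\overline{HH}$ assigns to each edge an alternating word in its two orientations. These words are the cells of $S^\infty$, with two cells in each dimension. So the basis consists of the cells $\xi$ of the contractible regular CW complex $\mathcal X=(S^\infty)^E$.

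If the filling belonging to $\xi$ has $c(\xi)$ circles, its generator has $q$-degree
$$n(\dim\xi-c(\xi))=:-n|E|+2n\,h(\xi),\qquad h(\xi)\in\mathbb Z.$$
Since merges act by $1$ and splits by $w$, we get
$$\overline{HH}\{n|E|\}=\bigoplus_\xi A\,w^{h(\xi)}\xi\ \subset\ C_*(\mathcal X;A[w^{-1}]).\tag{1}$$
In $q$-degree $-n|E|+2n\lambda$, where $\lambda\in\frac1n\mathbb Z$, the complex $\overline{HH}_\alpha$ is therefore the cellular chain complex over $\mathbb F$ of the subcomplex $\{h\le\lambda\}$. Multiplication by $t$ is inclusion. The map $HH(\mathcal D_G)\to\overline{HH}$ is local, because both complexes are knot-like and its image contains the vertex classes.

A *constant source* of $\xi$ is a vertex of $G$ all of whose edges carry one-letter words pointing away from it. Let $\mathcal Y=[0,1]^E\subset\mathcal X$ use, for each edge, both $0$-cells and the $1$-cell in which both sites are cut. Counting circles gives
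$$h(\xi)=-\#\{\text{constant sources of }\xi\}\qquad\text{for cells }\xi\text{ of }\mathcal Y.\tag{2}$$

**Proof of Theorem D.** Let $G$ be complete bipartite, with two classes of $d+1$ vertices. Let $f_0,f_1$ be the two orientations in which all edges point from one class to the other. Both have $h=-(d+1)$. Label all circles by $1$ in each, and let $z\in H^0(HH(\mathcal D_G)_\alpha)$ be the difference. It is torsion, because $\mathcal X$ is connected and the map to $\overline{HH}$ is local.

Along an edge path in $\mathcal X$ from $f_0$ to $f_1$, the number of sources in the first class goes from $d+1$ to $0$ in steps of at most one. When it equals $1$, the other class has no source, so $h=-1$. Thus $f_0$ and $f_1$ lie in different components of $\{h<-1\}$. By (1), $t^{dn-1}z\ne0$.

Proposition 3.2 transfers this class to the knot $K=L_m$, for a large $m$ independent of $\alpha$. So $C(K)_\alpha$ has a summand $\mathbb F[t]\xrightarrow{t^j}\mathbb F[t]$ with $j\ge dn$.

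For Gornik's specialization, his filtered complex is obtained by setting $t^N=1$. This summand then gives a nonzero differential changing $q$-degree by $2N\lceil j/N\rceil\geq 2dn$. Lee's case is $N=2$. For the reduced Bar-Natan spectral sequence, use $X^2-X$ and set $t=1$. ∎

## 5. Realizing cubes of knots

Let $D$ be a based diagram whose set $V$ of sites, all wide, is divided into nonempty groups $V_j^0,V_j^1$ for $1\le j\le r$. At each site, call one filling *initial* and the other *final*.

Faces of the cube $[0,1]^r$ are words $u\in\{0,1,*\}^r$. Let $D_u$ have the final filling on $V_j^{u_j}$ whenever $u_j\ne*$, and the initial filling elsewhere. Let $\ell(u)$ be its number of final fillings. Assume that every $D_u$ is a knot. Form the complex
$$\mathbf C=\bigoplus_u C(D_u)\{-n\ell(u)\},$$
with the $u$-th term shifted down $\dim u$ degrees. The differential includes the saddle maps from each face to its facets, with cellular signs. By Lemma 2.1, $\mathbf C$ is knot-like and the inclusion of each corner is local.

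**Theorem 5.1.** There are a knot $K$ and an integer $b$, independent of $\alpha$, such that
$$\nu_\alpha(\mathbf C)-2n(r+1)\ \le\ \nu_\alpha(K)-nb\ \le\ \nu_\alpha(\mathbf C).$$
Each corner knot $D_u$ is joined to $K$ by a connected cobordism of genus $(b-\ell(u))/2$. If $r=1$ and $D_*$ is the unknot, then
$$\nu_\alpha(K)=\min_{u=0,1}\bigl(\nu_\alpha(D_u)+n(b-\ell(u))\bigr).\tag{3}$$

*Proof.* Choose $c_0$ as in (F5) for all fillings of $D$, and choose an integer $\mu>c_0+|V|$. Let $G_j$ be the complete bipartite graph on $V_j^0\sqcup V_j^1$, with every edge repeated $\mu$ times. Let $E$ be the set of all edges of these graphs.

Replace each site $v$ of $D$ by a row with one site for each edge at $v$, placed so that the entirely open row is the final filling. A row with $i>0$ cuts is then the initial filling together with $i-1$ circles. Pair the sites along edges as in §4, and add narrow handles to get a connected handle diagram $\mathcal D$. Let $K=L_m$ for large $m$, and put
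$$b=k(\mathcal D)+|V|-|E|.$$

Let $\Lambda_j$ be the tensor factor of $\Lambda$ belonging to $G_j$. Let $f_0$ be the orientation from $V_j^0$ to $V_j^1$, and $f_1$ its reverse. Let $\Lambda'_j$ be the subcategory with objects $f_0,f_1$ and all morphisms between them except those from $f_1$ to $f_0$.

In $T(a,a')$, let the contravariant variable $a$ control the $V_j^0$-rows and let $a'$ control the $V_j^1$-rows. Thus all sites of these rows are cut in $T(f_1,f_0)$. Let $HH'\subset HH(\mathcal D)$ be the subcomplex obtained by using every $\Lambda_j'$ in place of $\Lambda_j$.

*Step 1: comparison of $\mathbf C$ with $HH'$.* In the bar complex of $\Lambda'_j$, take the two words of length zero and the word given by the product of saddles from $f_0$ to $f_1$. Label all circles in the rows by $1$. Opening all sites of an entirely cut row merges its circles into the strands and performs one further saddle. So we obtain a graded chain map
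$$\mathbf C\{n(|V|-|E|)\}\longrightarrow HH'.\tag{4}$$

Filter $HH'$ by faces $u$. Here $u_j$ is $0$, $1$ or $*$ according as the $j$-th word uses only $f_0$, only $f_1$, or both. The piece belonging to $u$ is obtained from $D_u$ and some circles by identifications. Indeed, an edge of $G_j$ identifies two pairs of arcs if $u_j\ne*$, and all four of its arcs if $u_j=*$. The identification graph is connected because $\mathcal D$ is connected.

By Lemma 3.3, the cone of (4) on this piece is a shift of $C(D_u)\otimes_AZ_u$, where $w$ is null-homotopic on $Z_u$. There are $r+1$ possible dimensions of faces. So $w^{r+1}$ kills the cohomology of the specialized cone of (4). Hence (4) is local, and
$$\nu_\alpha(\mathbf C)-2n(r+1)\le\nu_\alpha(HH')-n(|V|-|E|)\le\nu_\alpha(\mathbf C)\le c_0n.\tag{5}$$

*Step 2: $(HH(\mathcal D)/HH')_\alpha$ is acyclic in $q$-degrees below $n(2\mu-c_0-|E|)$.* We enlarge $\Lambda'_j$ to $\Lambda_j$ one index at a time. Suppress $j$ and the other Hochschild constructions, which preserve quasi-isomorphisms. Using bar resolutions, define
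$$\Gamma T(a,a')=T(a,f_0)\otimes^L_{\Lambda(f_0,f_0)}\Lambda(f_0,a'),$$
$$\Gamma'T(a,a')=\Lambda(a,f_1)\otimes^L_{\Lambda(f_1,f_1)}T(f_1,a').$$
These operations act on different variables, and each maps naturally to the identity.

We claim that $\Gamma T(a,a')\to T(a,a')$ is a quasi-isomorphism if $a'$ leaves no row entirely open. The left side starts with entirely cut rows and identifies the two arcs at each site that is open in $a'$. Perform these identifications in turn. Since a cut remains in each row, at every step one of the two pieces being joined is a circle distinct from the other piece. The claim follows from
$$(M\otimes A)\otimes^L_{A\otimes A}A\simeq M,$$
where the equivalence is the merge map. The same holds for $\Gamma'$ and $a$.

Let $Q$ be the total complex of
$$\Gamma\Gamma'T\longrightarrow\Gamma T\oplus\Gamma'T\longrightarrow T.$$
Then $Q(a,a')$ is acyclic unless both $a$ and $a'$ leave some row entirely open. In particular it is acyclic at $(f_0,f_0)$, $(f_1,f_1)$ and $(f_1,f_0)$. These are the only pairs occurring in $HH(\Lambda';Q)$, so that complex is acyclic.

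The module $\Lambda(f_0,-)$ restricts to $\Lambda'(f_0,-)$. For a bimodule $M(-)\otimes\Lambda(f_0,-)$, both Hochschild complexes therefore compute $M(f_0)$. The same argument applies to $\Lambda(-,f_1)$. Consequently $HH(\Lambda';-)\to HH(\Lambda;-)$ is a quasi-isomorphism on $\Gamma T$, $\Gamma'T$ and $\Gamma\Gamma'T$. It follows that
$$HH(\Lambda;T)/HH(\Lambda';T)\simeq HH(\Lambda;Q).$$

It remains to estimate $q$-degrees, now counting the sites of all the graphs. A filling with $i$ cut sites has $T$ supported in $q$-degrees at least $-n(c_0+i)$. The same bound holds for $Q$, since a morphism changing a site has $q$-degree at least $n$. A bar word contributes at least $n$ more for each edge on which $a$ and $a'$ disagree. In units of $n$, the contribution of an edge is therefore at least
$$-1\ \text{(one site cut)},\qquad -2+1\ \text{(both cut)},\qquad +1\ \text{(both open)}.$$
If $Q(a,a')$ is not acyclic, the $\mu$ edges between two entirely open rows are of the last kind. Filtering by word length proves Step 2.

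*Step 3: conclusion.* By Proposition 3.2(3), the inclusion $HH'\to HH(\mathcal D)$ is local. By (5) and the choice of $\mu$, the bound in Step 2 exceeds $\nu_\alpha(HH')$. Hence
$$\nu_\alpha(K)-nk(\mathcal D)=\nu_\alpha(HH(\mathcal D))=\nu_\alpha(HH'),$$
and (5) gives the stated inequalities.

At a corner $u$ the rows contain $|E|-|V|+\ell(u)$ circles. Their births, followed by the saddles of Proposition 3.2(1), give a cobordism from $D_u$ to $K$. It is connected because it has no deaths, and its genus is $(b-\ell(u))/2$.

Finally, suppose $r=1$ and $D_*$ is the unknot. The piece of $HH'$ belonging to $*$ then lies in degrees $\le-1$, up to equivalence. So the two corner pieces surject onto $H^0(HH'_\alpha)$. Their summands involving $Z_u$ contribute only torsion, and their other summands map locally. This proves (3). ∎

**Proof of Theorem A.** Choose Seifert surfaces of a common genus $g\ge1$ for $K_0$ and $K_1$, each written as a disc with $2g$ bands. Take the boundary sum of the discs. We obtain an unknot with two families of oriented bands, where surgery on the $i$-th family gives $K_i$. Shrink each band to a site by an isotopy.

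Apply Theorem 5.1 with $r=1$, and put $g'=(b-2g)/2$. By (3),
$$s_\alpha(K)=\max_i s_\alpha(K_i)-g'.$$
The cobordisms of genus $g'$ give $\phi(K)\ge\max_i\phi(K_i)-g'$ for every slice-torus invariant $\phi$. Let $K_0\vee K_1$ be the connected sum of $K$ with $g'$ positive trefoils. ∎

Taking mirrors, we can also realize minima. Using the unknot and the trefoil, we can therefore *truncate*: for each $K$ there is a knot with invariants $\min\{1,\max\{0,s_\alpha(K)\}\}$.

## 6. Detecting the characteristic

We prove Theorem C(1). Fix a prime $p$.

### A square of knots

Attach a disc to a circle $\gamma$ by a map of degree $p$. Choose a flag triangulation $\Delta$ of this space in which $\gamma$ is a cyclic union of four arcs $\gamma_1,\dots,\gamma_4$, each a full subcomplex. A barycentric subdivision of a suitable triangulation will do. The class $[\gamma]\in H_1(\Delta;\mathbb F)$ is nonzero exactly when $\operatorname{char}\mathbb F=p$.

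Number the sides of a square $\square$ cyclically. For a face $u$, let $\Delta_u$ be the intersection of the arcs $\gamma_i$ over all sides $i$ containing $u$. This is a point for a corner and an arc for a side. For the whole square put $\Delta_u=\Delta$.

Let $G$ have eight vertices over each vertex of $\Delta$. Join two of them when their images are distinct and nonadjacent in $\Delta$. Form rings and wide handles as in §4. Into each ring over $v\in\Delta$, insert an unpaired wide site of *type $i$* for every $i$ with $v\notin\gamma_i$.

For a face $u$, cut the sites of type $i$ if $u$ lies in side $i$, and open them otherwise. Let $\ell(u)$ be the number of these cuts. The unpaired sites of a ring over $v$ are then all open exactly when $v\in\Delta_u$.

Add a narrow handle from every arc to the arc containing the base point. Then add further narrow handles so that all nine fillings are connected. This is possible for the following reason. Narrow handles can absorb closed components. They can also change, by any transposition, the bijection from outgoing to incoming legs of the unpaired sites. So we can achieve any such bijection. Each type has an even number of sites, so we may copy the connectivity of a disc with one genus one pair of bands for each pair of sites of the same type. Attaching any collection of these pairs of bands leaves the boundary connected.

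Proposition 3.2, with $m$ large, now gives nine knots $J_u$. Form
$$\mathbf J=\bigoplus_u C(J_u)\{n\ell(u)\},$$
with the $u$-th term shifted *up* $\dim u$ degrees, and with saddles from cut to open. By (F5), $\mathbf J$ is dual to the complex $\mathbf C$ of the mirror diagram, with open as the initial filling. So $\nu_\alpha(\mathbf C)=-\nu_\alpha(\mathbf J)-2n$.

Define $\mathbf J'$ and $\mathbf J''$ in the same way, using the complexes $HH$ and $\overline{HH}$. The map $\mathbf J'\to\mathbf J''$ is local. Define $\lambda_\alpha$ by
$$\nu_\alpha(\mathbf J')=-n|E|+2n\lambda_\alpha .$$
Proposition 3.2(2) and Theorem 5.1 with $r=2$ give a knot $K$ and a constant $b'$, independent of $\alpha$, with
$$\lambda_\alpha\le s_\alpha(K)-b'\le\lambda_\alpha+3.\tag{6}$$

After the shift by $n\ell(u)$, formula (1) holds at each face with a function $h_u$. Formula (2) holds for $h_u$ if we count only the constant sources lying over $\Delta_u$. Therefore a nontorsion cycle of $\mathbf J''_\alpha$ in $q$-degree $-n|E|+2n\lambda$ is, up to a scalar, the same thing as

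$(*)$ an augmentation-preserving chain map $C_*(\square;\mathbb F)\to C_*(\mathcal X;\mathbb F)$ sending each face $u$ into $\{h_u\le\lambda\}$.

### In characteristic $p$, we have $\lambda_\alpha\ge-2$

Otherwise there is a map $(*)$ with $\lambda=-3$. Consider a cell $\xi$ of dimension at most two with $h_u(\xi)\le-3$. Any vertex of $\xi$ has at least three sources over $\Delta_u$. At most two edges of $G$ vary in $\xi$, and each meets at most one of these sources. So $\xi$ has a constant source over $\Delta_u$.

On the subcomplex of cells having a constant source, send each cell to the image in $\Delta$ of its set of constant sources. This image is a simplex, because $\Delta$ is flag. The assignment reverses inclusion, so it defines a simplicial map of barycentric subdivisions.

Composing gives an augmentation-preserving chain map $C_*(\square)\to C_*(\operatorname{sd}\Delta)$. It carries $u$ into the order complex of the simplices meeting $\Delta_u$. That complex deformation retracts onto $\Delta_u$, so it is acyclic for every proper face $u$.

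By the acyclic carrier theorem, the image of $\partial\square$ is homologous to $\pm\gamma$. But this image is a boundary, whereas $[\gamma]\neq0$. This is a contradiction.

### In every other characteristic, we have $\lambda_\alpha\le-7$

Now $\gamma$ bounds. So there is an augmentation-preserving chain map $C_*(\square)\to C_*(\operatorname{sd}\Delta)$ carrying each $u$ into $\Delta_u$.

For a simplex $\omega$ of $\Delta$, let $\mathcal Y_\omega$ be the face of the cube $\mathcal Y$ on which all vertices over $\omega$ are constant sources. It is nonempty, since those vertices are pairwise nonadjacent. The assignment
$$(\omega_0\subset\dots\subset\omega_j)\longmapsto\mathcal Y_{\omega_0}$$
is an acyclic carrier on $\operatorname{sd}\Delta$. Composing with a carried chain map gives a map $(*)$ with $\lambda=-8$ and image in $\mathcal Y$. This is a nontorsion cycle $z$ of $\mathbf Y_\alpha$, where $\mathbf Y\subset\mathbf J''$ is spanned by the cells of $\mathcal Y$.

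We show that $wz$ lifts to $\mathbf J'_\alpha$. Use a separate bar resolution for each handle. Let $\widetilde{\mathbf Y}\subset\mathbf J'$ be the subcomplex in which each wide handle uses only the two words of length zero and the saddle defining $\mathcal Y$. Narrow handles are unrestricted.

The map $\widetilde{\mathbf Y}\to\mathbf Y$ is surjective. By Lemma 3.3, its specialized kernel is filtered by pieces indexed by pairs $(u,\xi)$. The cohomology of such a piece is killed by $w$ and lies in degrees at most $\dim u-\dim\xi-1$. Only the pieces with $\dim u=2$ and $\dim\xi=0$ contribute to $H^1$, and their direct sum is a subcomplex. Thus $w$ kills $H^1$ of the kernel.

So $wz$ lifts to a cycle, which is necessarily nontorsion. Hence $\lambda_\alpha\le-7$.

### Conclusion

By (6), $s_\alpha(K)\ge b'-2$ in characteristic $p$, and $s_\alpha(K)\le b'-4$ otherwise. Add positive or negative trefoils so that the former values are at least $1$ and the latter are at most $0$. Truncation gives the required knot. Connected sums of these knots, trefoils and their mirrors give the remaining assertion of Theorem C(1). ∎

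## 7. Detecting $N$

Let $\kappa$ be the closure of $\sigma_1^5\sigma_2^{-1}\sigma_1^{-3}\sigma_2^{-1}$, which is the knot $10_{125}$. Lewark [Le] proved that $s_N(\kappa)\in\{0,1/(N-1)\}$, and the case $N=5$ is worked out in [LL, §1.2]. We need the exact value in general, so we give a direct proof.

**Proposition 7.1.** If $\alpha$ is regular, then $s_\alpha(\kappa)=1/(N-1)$.

*Proof.* We use two standard simplifications (compare [Kr]). First, on two parallel strands,
$$\sigma^k\simeq\bigl[R\to B_1\xrightarrow{y'-y}B_2\xrightarrow{y'-x}B_3\xrightarrow{y'-y}\cdots\to B_k\bigr]\{-kn\},\qquad B_i=B\{1-2i\}.\tag{7}$$
Here $x,y$ are the bottom dots and $y'$ is the top dot on the second strand.

Second, the two crossings $\sigma_2^{-1}$ form an antiparallel negative clasp. Simplifying it gives
$$C(\kappa)\simeq\Bigl[C(T_{2,5}\#T_{2,-3})\{2n+2\}\xrightarrow{S}M\{n+2\}\xrightarrow{y'-y}M\{n\}\Bigr].\tag{8}$$
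The terms are placed in degrees $-2,-1,0$, and $M\simeq C(T_{2,2})$ is the complex of the closure of $\sigma^5\sigma^{-3}$.

To see (8) over any field, apply the octahedral axiom to $R\to B\to R$ at one crossing of the clasp, and simplify by Reidemeister moves. For degree reasons the first map is a multiple of the saddle. The multiple is nonzero because the clasp has an unknotted closure.

*Lower bound on $\nu_\alpha$.* Put $A'=A[y]/\delta(x,y)$. Up to shifts, the closure of (7) is
$$A\otimes A\twoheadrightarrow A'\xrightarrow0A'\xrightarrow{y-x}A'\xrightarrow0\cdots .$$
Cancel unit entries over $A$. This leaves one generator in degree $0$, of $q$-degree $-kn$, and none in degree $1$. For odd $k$, the other generators have bidegrees
$$(2i,\,-kn-4i)\quad\text{and}\quad(2i+1,\,-kn-2n-4i),\qquad 1\le i\le (k-1)/2.$$
By (F5), the three degree $2$ generators for $T_{2,5}\#T_{2,-3}$ have $q$-degree $-3n-4$. So (8) has a free model whose degree $0$ generators have $q$-degrees $-n-2$ and $-n$. Thus $\nu_\alpha(\kappa)\ge-n-2$.

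*A cycle attaining the bound.* Using (7), identify $M$ with $\operatorname{Hom}^\bullet(\sigma^3,\sigma^5)$, up to shift. Closing the second strand of a morphism is the saddle $S'$ reverse to $S$. Thus $SS'=\delta(y,y')$, and $S'$ kills multiples of $y'-y$.

Define three elements of this Hom complex:

* $\iota$ is the identity on $R,B_1,B_2,B_3$;
* $\eta$ is the identity $B_3\to B_4$, and zero elsewhere;
* $\theta$ is the identity $B_2\to B_4$ and $B_3\to B_5$, and zero elsewhere.

From (7) we read off
$$\partial\iota=(y'-y)\eta,\qquad \partial\eta=(y'-x)\theta,\qquad \partial\theta\in(y'-y)M.$$
In particular $S'\theta$ is a cycle. Put
$$g(x,y)=\frac{\delta(y,y)-\delta(y,x)}{y-x}.$$
By (F3), $\delta(y,y')=(y'-x)g$ on $B$. Therefore
$$S(S'\theta)=\partial(g\eta),\qquad (y'-y)g\eta=\partial(g\iota).$$
So, with suitable signs, $(S'\theta,\pm g\eta,\pm g\iota)$ is a cycle in (8).

The identity of $R$ in the last term has $q$-degree $-3n$, and $g$ has $q$-degree $2n-2$. The cycle therefore has $q$-degree $-n-2$. Its principal part is $g(\rho t,\rho t)$ times a generator of the localized cohomology. Up to sign, $g(x,x)$ is the second Taylor coefficient of $P$ at $x$, so this part is nonzero for regular $\alpha$. Hence $\nu_\alpha(\kappa)=-n-2$. ∎

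## 8. Linear independence

**Proof of Theorem B.** (1) Let $\phi_1,\dots,\phi_r$ be distinct invariants of the form $s_\alpha$. For $i\ne j$, some knot satisfies $\phi_i>\phi_j$. Take a multiple of it and add positive or negative trefoils to get $\phi_i\ge1$ and $\phi_j\le0$.

For fixed $i$, take the minimum of these knots over $j\ne i$, and truncate. This gives a knot $K_i$ with $\phi_i(K_i)=1$ and $\phi_j(K_i)=0$ for $j\neq i$. Linear independence follows.

(2) Theorem C(1) separates different characteristics. Proposition 7.1 separates different values of $N$.

(3) By (2), a nontrivial relation would give $\tau=\sum_i c_is_{N_i}$ with distinct $N_i$. Choose $K_i$ as in (1), and let $U$ be the unknot. By Theorem A, $c_i=\tau(K_i\vee U)$ is a nonnegative integer. The trefoil gives $\sum_i c_i=1$. Hence $\tau=s_N$ for some $N$.

For $N\ge3$ this is impossible, because $s_N(\kappa)$ is not an integer. For $N=2$ it contradicts the theorem of Hedden and Ording [HO] that $2\tau\ne s^{\mathbb Q}$. ∎

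**Proof of Theorem C(2).** Consider the sequences $(n\,s_{n+1}(K))_{n\ge1}$ as $K$ ranges over all knots. They form a group, which is closed under pointwise maximum by Theorem A. The trefoil gives the sequence $n$, and $\kappa$ gives the constant sequence $1$. So the group contains $v_j(n)=\max\{0,j-n\}$ for every integer $j$.

The second difference $v_{j+1}-2v_j+v_{j-1}$ is the indicator of $n=j$. These indicators, together with $1$ and $n$, generate all eventually affine integer sequences. ∎
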